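\documentclass{amsart}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Failure of the Beauville--Bogomolov decomposition]{Failure of the Beauville--Bogomolov decomposition for simply connected varieties in every positive characteristic}
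\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Beauville--Bogomolov decomposition fails for simply connected varieties in every characteristic $p>0$, and that infinitesimal coverings do not repair it. For every power $q$ of $p$ and every $r\geq1$ we construct a smooth projective variety $X$ of dimension $r(q-1)$ with trivial canonical bundle and with $H^*(X,\cO_X)=k[x]/(x^{r+1})$, where $\deg x=q-1$. For $r\geq2$ and $q\geq3$ this variety is simply connected, is not a product, and is neither Calabi--Yau nor symplectic. It does not lift to characteristic zero. If moreover $q\geq5$, its fundamental group scheme is trivial.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Bogomolov and Beauville \cite{bogomolov,beauville}, a complex projective manifold with trivial canonical bundle has a finite \'etale covering which is a product of an abelian variety, Calabi--Yau manifolds and irreducible symplectic manifolds. The theorem has two halves. The first separates the abelian factor from a simply connected one. The second says that the simply connected factor is built from just two kinds of pieces. In particular, the cohomology algebra of its structure sheaf is a tensor product of algebras $\mathbb C[x]/(x^2)$, with $x$ of any degree, and algebras $\mathbb C[x]/(x^{r+1})$, with $x$ of degree two.

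In positive characteristic, the first half was studied by Patakfalvi and Zdanowicz \cite{pz}. They split off the abelian factor of a weakly ordinary variety after passing to an \'etale covering and an infinitesimal torsor, and they show that weak ordinarity cannot be omitted. The present paper concerns the second half.

Here one exception is classical. A supersingular Enriques surface in characteristic two is simply connected and has trivial canonical bundle, but $H^1(\cO)\neq0$ \cite{bm}. Srivastava \cite{srivastava} showed that its Hilbert schemes of points are simply connected and symplectic without being irreducible symplectic. These varieties, like the quotients by infinitesimal group schemes studied in \cite{reid}, carry non-trivial infinitesimal torsors. They therefore leave open the possibility that the decomposition survives once simple connectedness is understood in the sense of Nori's fundamental group scheme \cite{nori}. This leads to the following questions about a smooth projective variety $X$ with trivial canonical bundle.

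\begin{description}
\item[Question 1] Suppose that $X$ has no non-trivial torsors under finite group schemes. Is $X$ a product of Calabi--Yau and symplectic varieties?
\item[Question 2] Under the same assumption, is $H^*(X,\cO_X)$ a tensor product of algebras of the two types above?
\end{description}

We answer both questions in the negative, in every characteristic $p>0$. To our knowledge, no counterexample to either was known in any characteristic.

The examples are given by explicit equations. Let $q$ be a power of $p$, let $r\geq1$, and let $\ell_1,\ldots,\ell_{r+q}$ be general linear forms in the Pl\"ucker coordinates of the Grassmannian of $r$-dimensional subspaces of $k^{r+q}$. We put
\[
X=\Big\{S\in\Gr(r,r+q)\ :\ \sum_{a=1}^{r+q}\ell_a(S)\,v_a^q=0\ \text{ for all }v\in S\Big\}.
\]
This is a smooth variety of dimension $r(q-1)$ with trivial canonical bundle. Our main computation (Theorem \ref{thm:ring}) gives
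\[
H^*(X,\cO_X)\simeq k[x]/(x^{r+1}),\qquad \deg x=q-1.
\]
For $r\geq2$ and $q\geq3$ we prove that $X$ is simply connected, is not a product, and is neither Calabi--Yau nor symplectic. For $q\geq5$ its fundamental group scheme is trivial (see Theorem \ref{thm:main}). Thus Questions 1 and 2 have negative answers already in dimension $2p-2$ for $p\geq5$, and in dimensions $14$ and $16$ for $p=2$ and $p=3$. The case $q=3$ gives simply connected varieties of every even dimension at least four which have the algebra $H^*(\cO)$ of a hyperk\"ahler manifold but no symplectic form.

Calabi--Yau varieties need not lift to characteristic zero \cite{hirokado,schroer}, although they do under suitable cohomological assumptions \cite{bt}. Our varieties do not lift either, for a simple Hodge-theoretic reason (see Theorem \ref{thm:lift}).

Frobenius pullbacks of homogeneous bundles were used to produce counterexamples to Kodaira vanishing in \cite{lr,totaro}, and our construction uses bundles of the same kind. Complex manifolds with trivial canonical bundle whose algebra $H^*(\cO)$ has one generator were studied by Krug \cite{krug}.

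Our examples are covered by lines when $q\geq5$, and the method says nothing about the following problem.
\begin{description}
\item[Open question] Does Question 1 have a positive answer in all dimensions if $X$ is not uniruled?
\end{description}

\subsection{Notation and basic definitions}

We work over an algebraically closed field $k$ of characteristic $p>0$, and $\ell$ is a prime different from $p$. A sheaf is \emph{acyclic} if all its cohomology groups vanish, including $H^0$. \emph{Simply connected} refers to the \'etale fundamental group.

Since Hodge symmetry fails in characteristic $p$, several definitions of the two building blocks are in use. We adopt permissive ones, which makes our negative results stronger.

\begin{defin}\label{def:blocks}
Let $Y$ be a smooth projective variety with $\omega_Y\simeq\cO_Y$. We call $Y$ \emph{Calabi--Yau} if either $H^i(Y,\cO_Y)=0$ for all $0<i<\dim Y$, or $H^0(Y,\Omega^i_Y)=0$ for all $0<i<\dim Y$. We call $Y$ \emph{symplectic} if it carries an everywhere non-degenerate $2$-form.
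\end{defin}

We fix $q=p^e$ with $e\geq1$ and an integer $r\geq1$, and we put
\[
N=r+q,\qquad n=r(q-1).
\]
Let $V=k^N$ and let $G=\Gr(r,V)$, a variety of dimension $rq$. It carries the tautological sequence
\[
0\to\cS\to V\otimes\cO_G\to\cQ\to0,
\]
where $\cS$ has rank $r$ and $\cQ$ has rank $q$. We write $H=\det\cS^*\simeq\det\cQ$, so that $\omega_G\simeq H^{-N}$.

The letter $F$ denotes the $q$-th power Frobenius. We put $V'=V\otimes_{k,F}k$, so that $F^*(V\otimes\cO_G)=V'\otimes\cO_G$, and we put $U=(V')^*$. For $v\in V$ we write $v'=v\otimes1$, so $(cv)'=c^qv'$. For a subspace $S\subset V$ we write $S'\subset V'$ for the corresponding subspace.

\subsection{Structure of the paper}

Section \ref{sec:prelim} lists the results we quote. In Section \ref{sec:construction} we construct $X$ and a differential form on it. Section \ref{sec:cohomology} computes $H^*(X,\cO_X)$, and Section \ref{sec:topology} treats $\ell$-adic cohomology and fundamental groups. The comparison with characteristic zero is carried out in Section \ref{sec:comparison}.

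\section{Preliminaries}\label{sec:prelim}

\subsection{Polynomial representations}

For a partition $\lambda$ with at most $m$ parts, let $\nabla_\lambda$ be the Schur module of $\GL_m$ of highest weight $\lambda$, so that $\nabla_{(d)}=\Sym^d$. Let $L_\lambda$ be the simple module of highest weight $\lambda$. For a representation $M$ of $\GL_m$ and a vector bundle $\cV$ of rank $m$, we denote the associated bundle by $M(\cV)$. We use the following facts, valid in every characteristic.

\begin{enumerate}[(R1)]
\item The simple polynomial representations of degree $d$ are the $L_\lambda$ with $|\lambda|=d$. The composition factors of $\nabla_\lambda$ are $L_\lambda$, once, and modules $L_\mu$ with $\mu<\lambda$ in the dominance order. The same holds for $\bigotimes_j\Lambda^{a_j}$, where the $a_j$ are the column lengths of $\lambda$. See \cite[II.2]{jantzen}.
\item The $e$-th Frobenius twist of $L_\lambda$ is $L_{q\lambda}$ \cite[II.3]{jantzen}. In particular $L_{(q^i)}(\cV)=\Lambda^iF^*\cV$, where $(q^i)$ is the partition with $i$ parts equal to $q$.
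\item Let $f$ be the projection from the bundle of complete flags in $\cV$. Let $\cL_1,\ldots,\cL_m$ be the graded pieces of the tautological flag, where $\cL_1$ is the quotient and $\cL_m$ the subbundle. Then $Rf_*(\bigotimes_j\cL_j^{\lambda_j})=\nabla_\lambda(\cV)$. This is Kempf's vanishing theorem \cite[II.4.5]{jantzen}.
\item The module $\Sym^d(A\otimes B)$ has a natural filtration whose graded pieces are $\nabla_\lambda(A)\otimes\nabla_\lambda(B)$, one for each partition $\lambda$ of $d$ \cite[III.1]{abw}.
\end{enumerate}

We also use the Koszul resolution attached to an exact sequence of vector bundles $0\to\cV_1\to\cV\to\cV_2\to0$:
\begin{equation}\label{eq:koszul}
0\to\Lambda^m\cV_1\to\Lambda^m\cV\to\Lambda^{m-1}\cV\otimes\cV_2\to\cdots\to\cV\otimes\Sym^{m-1}\cV_2\to\Sym^m\cV_2\to0.
\end{equation}

\subsection{Connectedness and Lefschetz theorems}

\begin{enumerate}[(L1)]
\item Let $f\colon Y\to\PP^m$ be a finite morphism with $Y$ irreducible. The preimage of any linear subspace of codimension less than $\dim Y$ is connected \cite[Th\'eor\`eme 7.1]{jouanolou}.
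\item A linear subspace $\Pi\subset\PP^m$ of dimension at least two satisfies the effective Lefschetz condition. Thus every vector bundle on the formal completion along $\Pi$ is the completion of a vector bundle on a neighbourhood of $\Pi$, and completion is fully faithful on such bundles \cite[Chapter IV, Theorem 1.5]{hartshorne}.
\item If $Y$ is smooth and $Z\subset Y$ is closed of codimension at least two, every finite \'etale covering of $Y\setminus Z$ extends to one of $Y$. A smooth projective rational variety is simply connected. See \cite[Expos\'es X and XI]{sga1}.
\end{enumerate}

\section{The construction}\label{sec:construction}

We first define $X$ as the zero locus of a section of a vector bundle and describe it as a linear section. We then check smoothness and exhibit a differential form of degree $q-1$.

\subsection{Two descriptions}

Put $\cE=F^*\cS^*\otimes H$. This bundle has rank $r$ and determinant $H^{N}$, and it fits into an exact sequence
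\begin{equation}\label{eq:E}
0\to F^*\cQ^*\otimes H\to U\otimes H\to\cE\to0.
\end{equation}
In particular $\cE$ is ample.

\begin{defin}
For $s\in\Hom(\Lambda^rV,U)=H^0(G,U\otimes H)$, let $X_s\subset G$ be the zero scheme of the image of $s$ in $H^0(G,\cE)$.
\end{defin}

Thus $S\in X_s$ if and only if the functionals in $s(\Lambda^rS)$ vanish on $S'$. These are the equations given in the introduction.

Consider the projective space $P$ of lines in $\Lambda^rV\oplus U$. The open set $P\setminus\PP(U)$ is the total space of $U\otimes\cO(1)$ over $\PP(\Lambda^rV)$. It contains, as a closed subvariety, the total space $T^\circ$ of the bundle $F^*\cQ^*\otimes H$ over $G$. Let $T\subset P$ be the closure of $T^\circ$. Its dimension is $rq+q=n+N$. The graph of $s$ is a linear subsp $\Gamma_s\subset P$ of codimension $N$ which is disjoint from $\PP(U)$. By \eqref{eq:E} we have, as schemes,
\begin{equation}\label{eq:section}
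X_s\simeq T^\circ\cap\Gamma_s=T\cap\Gamma_s.
\end{equation}
In particular $X_s$ is never empty.

\begin{lemma}\label{lem:smooth}
For general $s$, the scheme $X_s$ is smooth of pure dimension $n$, and its canonical bundle is trivial.
\end{lemma}
\begin{proof}
Since $H$ is very ample, the sections of $U\otimes H$ realize every $1$-jet at every point of $G$. The same therefore holds for their images in $\cE$. At a given point, vanishing with derivative of rank less than $r$ is a condition of codimension $r+(rq-r+1)>\dim G$. So a general section is transverse to the zero section. By adjunction, the canonical bundle is the restriction of $\omega_G\otimes\det\cE\simeq\cO_G$.
\end{proof}

\subsection{A form of degree $q-1$}

Forms coming from the canonical connection on a Frobenius pullback were used by Koll\'ar \cite{kollar}. The next construction is of the same nature.

\begin{prop}\label{prop:form}
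For general $s$ we have $H^0(X_s,\Omega^{q-1}_{X_s})\neq0$.
\end{prop}
\begin{proof}
By \eqref{eq:E}, the restriction of $s$ to $X_s$ is a section of $F^*\cQ^*\otimes H$. Local frames of $\cQ^*$ and $H$ express it as a $q$-tuple of functions $\varphi=(\varphi_1,\ldots,\varphi_q)$. Put
\[
\eta(\varphi)=\sum_{j=1}^q(-1)^{j-1}\varphi_j\,d\varphi_1\wedge\cdots\wedge\widehat{d\varphi_j}\wedge\cdots\wedge d\varphi_q.
\]
For any function $u$ we have $\eta(u\varphi)=u^q\eta(\varphi)$. A change of frame of $\cQ^*$ multiplies $\varphi$ by a matrix $g$ whose entries are $q$-th powers. Then $dg=0$, so $\eta(g\varphi)=\det(g)\eta(\varphi)$. Hence the local forms glue to a section $\eta$ of
\[
\Omega^{q-1}_{X_s}\otimes\det F^*\cQ^*\otimes H^q\simeq\Omega^{q-1}_{X_s}.
\]

To see that $\eta\neq0$, fix $S\in G$ and extend the above frame to a local frame of $U\otimes H$. Near $S$ we then have $s=(\varphi_1,\ldots,\varphi_q,f_1,\ldots,f_r)$, where the $f_i$ cut out $X_s$. All $1$-jets occur and $r+q-1\leq rq$. We may therefore choose $s$ with value $(1,0,\ldots,0)$ at $S$ and with
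\[
d\varphi_2,\ldots,d\varphi_q,df_1,\ldots,df_r
\]
linearly independent at $S$. Then $X_s$ is smooth of dimension $n$ at $S$, and $\eta(S)\neq0$.

These two conditions are open on the incidence variety $\{(s,S):S\in X_s\}$. That variety is irreducible, being a vector bundle over $G$, and it surjects onto the space of all $s$. So for general $s$ the conditions hold at some point of $X_s$.
\end{proof}

From now on we fix a general $s$ and write $X=X_s$.

\section{Cohomology of the structure sheaf}\label{sec:cohomology}

The Koszul complex resolves $\cO_X$ by the bundles
\[
\Lambda^i\cE^*=\Lambda^iF^*\cS\otimes H^{-i},\qquad 0\leq i\leq r.
\]
We show that each of them has one-dimensional total cohomology, and then we compute products.

\subsection{The terms of the Koszul complex}

The next two lemmas are close to the characteristic-free form of Kapranov's orthogonality relations, due to Buchweitz, Leuschke and Van den Bergh \cite{blv}. We give direct proofs.

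\begin{lemma}\label{lem:Q}
Let $1\leq t\leq r$.
\begin{enumerate}[i)]
\item If $\lambda=(\lambda_1,\ldots,\lambda_q)$ is a partition with $\lambda_q<t$, then $\nabla_\lambda(\cQ)\otimes H^{-t}$ is acyclic.
\item If $M$ is a polynomial representation of $\GL_q$ of degree less than $tq$, then $M(\cQ)\otimes H^{-t}$ is acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
By (R3), the cohomology in i) is that of $\bigotimes_j\cL_j^{\lambda_j-t}$ on the variety of flags
\[
S=S_r\subset S_{r+1}\subset\cdots\subset S_N=V,
\]
where $\cL_q$ has fibre $S_{r+1}/S_r$. Forgetting $S_r$ is a $\PP^r$-bundle. On its fibres $\cL_q$ has degree one and the other $\cL_j$ are trivial. Since $-r\leq\lambda_q-t\leq-1$, all direct images vanish. This proves i).

Every partition of an integer less than $tq$ has $\lambda_q<t$. By i), (R1) and induction on the dominance order, $L_\lambda(\cQ)\otimes H^{-t}$ is acyclic for all such $\lambda$. Part ii) follows by taking a composition series.
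\end{proof}

\begin{lemma}\label{lem:wedge}
Let $1\leq i\leq r$, and let $a=(a_1,\ldots,a_q)$ be non-negative integers with sum $iq$. The bundle
\[
\Lambda^{a_1}\cS\otimes\cdots\otimes\Lambda^{a_q}\cS\otimes H^{-i}
\]
is acyclic unless $a=(i,\ldots,i)$. In that case its total cohomology is one-dimensional and lies in degree $iq$.
\end{lemma}
\begin{proof}
Let $A=k^q$ and $m=iq$. Apply \eqref{eq:koszul} to the tautological sequence tensored with $A$, and twist by $H^{-i}$. The terms containing $\Sym^j(\cQ\otimes A)$ with $j<m$ are acyclic by Lemma \ref{lem:Q} ii). Hence, compatibly with the action of $\GL(A)$,
\[
H^c\big(G,\Lambda^m(\cS\otimes A)\otimes H^{-i}\big)\simeq H^{c-m}\big(G,\Sym^m(\cQ\otimes A)\otimes H^{-i}\big).
\]
Filter the bundle on the right as in (R4). The only partition of $m$ with at most $q$ parts and $\lambda_q\geq i$ is $(i^q)$. Its graded piece is $\cO_G\otimes(\det A)^i$, and all the others are acyclic by Lemma \ref{lem:Q} i). So the group on the left is $(\det A)^i$ for $c=m$ and is zero otherwise.

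The bundle in the statement is the summand of $\Lambda^m(\cS\otimes A)\otimes H^{-i}$ of weight $a$ for the diagonal torus of $\GL(A)$. This gives the result.
\end{proof}

\begin{prop}\label{prop:terms}
For $0\leq i\leq r$, the group $H^c(G,\Lambda^i\cE^*)$ is one-dimensional for $c=iq$ and vanishes otherwise.
\end{prop}
\begin{proof}
The case $i=0$ is clear, so let $i\geq1$. Let $B$ be the set of partitions of $iq$ with at most $r$ parts, each part being at most $q$. Its greatest element in the dominance order is $(q^i)$.

For $\nu\in B$, let $M_\nu=\bigotimes_{j=1}^q\Lambda^{a_j}k^r$, where $a_1,\ldots,a_q$ are the column lengths of $\nu$. By (R1), the composition factors of $M_\nu$ are $L_\nu$, once, and modules $L_\mu$ with $\mu<\nu$. Any such $\mu$ lies in $B$.

If $\nu\neq(q^i)$, then $M_\nu(\cS)\otimes H^{-i}$ is acyclic by Lemma \ref{lem:wedge}. By induction, $L_\nu(\cS)\otimes H^{-i}$ is acyclic for all these $\nu$. Consequently $L_{(q^i)}(\cS)\otimes H^{-i}$ has the same cohomology as $M_{(q^i)}(\cS)\otimes H^{-i}$. The former bundle is $\Lambda^i\cE^*$ by (R2), and the latter is the exceptional case of Lemma \ref{lem:wedge}.
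\end{proof}

\subsection{The multiplicative structure}

Exterior and cup products make $\bigoplus_iH^{iq}(G,\Lambda^i\cE^*)$ into an algebra. We allow $r\geq p$, so we must exclude the possibility that it is a divided power algebra. We do so by expressing the top product through the Jacobian of a birational morphism.

\begin{prop}\label{prop:power}
There is a class $\xi\in H^q(G,\cE^*)$ such that $\xi^r\in H^{rq}(G,\Lambda^r\cE^*)$ is non-zero.
\end{prop}
\begin{proof}
For $r=1$ this is Proposition \ref{prop:terms}, so assume $r\geq2$.

Let $\pi\colon Y\to G$ be the bundle of lines in $\cS$. Its tautological bundle $\cO(-1)$ is pulled back from $\PP(V)$, and $\omega_\pi\simeq\cO(-r)\otimes H$. Thus
\[
\cO(-N)\simeq\cO(-q)\otimes\omega_\pi\otimes H^{-1}.
\]
Put $\mathcal D=(\Sym^q\cS^*)^*$. Relative duality gives
\[
H^{N-1}(Y,\cO(-N))\simeq H^q(G,\mathcal D\otimes H^{-1}).
\]
Let $u$ generate $H^{N-1}(\PP(V),\cO(-N))$, and let $y$ be the class on the right which corresponds to the pullback of $u$. The $q$-th power map $F^*\cS^*\to\Sym^q\cS^*$ has a transpose $\theta\colon\mathcal D\to F^*\cS$. We define $\xi=\theta(y)$.

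Let $\rho\colon Z\to G$ be the fibre product of $r$ copies of $Y$ over $G$, and let $b\colon Z\to\PP(V)^r$ be the natural map. The wedge product of the $r$ lines defines a section
\[
\delta\in H^0\big(Z,\cO(1,\ldots,1)\otimes H^{-1}\big).
\]
Locally over $G$ it is the determinant of a generic matrix, so its zero scheme $D$ is a prime divisor. Outside $D$ the lines span $S$, and $b$ is an open immersion. Hence $b$ is birational. Moreover,
\[
\omega_Z\simeq\cO(-r,\ldots,-r)\otimes H^{r-N}\simeq b^*\omega_{\PP(V)^r}\otimes\cO_Z(qD).
\]
The divisor of the Jacobian of $b$ is supported on $D$ and is linearly equivalent to $qD$. The Jacobian is therefore a non-zero multiple of $\delta^q$.

The pullback $H^{r(N-1)}(\PP(V)^r,\omega)\to H^{r(N-1)}(Z,\omega_Z)$ is injective. Indeed, its composition with the trace is induced by an endomorphism of $\omega_{\PP(V)^r}$ which is the identity on a dense open set. It follows that
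\begin{equation}\label{eq:nonzero}
\delta^q\cdot b^*(u\boxtimes\cdots\boxtimes u)\neq0\quad\text{in }H^{r(N-1)}(Z,\omega_Z)\simeq H^{rq}(G,\omega_G).
\end{equation}

We now compute this class on $G$. By the K\"unneth formula and duality for $\rho$, the class $b^*(u\boxtimes\cdots\boxtimes u)$ corresponds, up to sign, to
\[
y^{\otimes r}\in H^{rq}(G,\mathcal D^{\otimes r}\otimes H^{-r}).
\]
Multiplication by $\delta^q$ corresponds to the contraction $\mathcal D^{\otimes r}\to H^{-q}$ with $\delta^q$, viewed as a section of $(\Sym^q\cS^*)^{\otimes r}\otimes H^{-q}$. Choose a local frame of $\cS$, and let $z_{j1},\ldots,z_{jr}$ be the coordinates on the $j$-th line. Since $q$ is a power of $p$,
\[
\delta^q=\det(z_{jc})^q=\det(z_{jc}^q).
\]
This identity says that the contraction is the composite
\[
\mathcal D^{\otimes r}\xrightarrow{\ \theta^{\otimes r}\ }(F^*\cS)^{\otimes r}\xrightarrow{\ \wedge\ }\Lambda^rF^*\cS=H^{-q}.
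\]
So the class in \eqref{eq:nonzero} is $\pm\xi^r$.
\end{proof}

Combining the two propositions, we obtain the main computation.

\begin{thm}\label{thm:ring}
There is an isomorphism of graded algebras
\[
H^*(X,\cO_X)\simeq k[x]/(x^{r+1}),\qquad\deg x=q-1.
\]
In particular $X$ is connected.
\end{thm}
\begin{proof}
The Koszul complex $\Lambda^\bullet\cE^*$ is a sheaf of differential graded algebras quasi-isomorphic to $\cO_X$. It yields a multiplicative spectral sequence
\[
E_1^{-i,c}=H^c(G,\Lambda^i\cE^*)\ \Rightarrow\ H^{c-i}(X,\cO_X).
\]
By Proposition \ref{prop:terms} there is one non-zero term for each $0\leq i\leq r$. It is one-dimensional and has total degree $i(q-1)$. A differential lowers $i$ and raises the total degree, so all differentials vanish.

Let $x\in H^{q-1}(X,\cO_X)$ correspond to $\xi$. Then $x^r$ corresponds to $\pm\xi^r$, which is non-zero by Proposition \ref{prop:power}. Hence $1,x,\ldots,x^r$ is a basis.
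\end{proof}

\begin{example}
For $r=1$ we obtain a smooth hypersurface of degree $q+1$ in $\PP^q$. For $r=q=2$ we obtain a surface with trivial canonical bundle and $h^1(\cO)=h^2(\cO)=1$, that is, a non-classical Enriques surface \cite{bm}.
\end{example}

\section{Topology and coverings}\label{sec:topology}

For the rest of the paper we assume that $r\geq2$ and $q\geq3$, so that $n\geq4$. We compare $X$ with the Grassmannian, first in cohomology, then for \'etale coverings, and finally for infinitesimal ones.

\subsection{$\ell$-adic cohomology}

The following is Sommese's Lefschetz theorem \cite{sommese}. We recall the proof, since it works in any characteristic.

\begin{lemma}\label{lem:lefschetz}
The restriction $H^j(G,\QQ_\ell)\to H^j(X,\QQ_\ell)$ is bijective for $j<n$ and injective for $j=n$. In particular $b_2(X)=1$.
\end{lemma}
\begin{proof}
On the bundle of one-dimensional quotients of $\cE$, the section $s$ defines a section of the ample line bundle $\cO(1)$. Its non-vanishing locus $W$ is smooth and affine, of dimension $rq+r-1$. Moreover $W$ is an $\mathbb A^{r-1}$-bundle over $G\setminus X$. Hence, up to a Tate twist,
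\[
H^j_c(G\setminus X,\QQ_\ell)\simeq H_c^{j+2r-2}(W,\QQ_\ell).
\]
By Artin vanishing and Poincar\'e duality, this group is zero for $j+2r-2<rq+r-1$, that is, for $j\leq n$.
\end{proof}

\subsection{\'Etale coverings}

\begin{prop}\label{prop:pi1}
The variety $X$ is simply connected.
\end{prop}
\begin{proof}
We first show that $T^\circ$ is simply connected. Given a connected finite \'etale covering of $T^\circ$, let $\widetilde T\to T$ be the normalization of $T$ in its function field. Taking the zero map in \eqref{eq:section}, we see that $T\cap\Gamma_0$ is the zero section $G\subset T^\circ$. By (L1), its preimage in $\widetilde T$ is connected. Since $G$ is simply connected, the covering has degree one.

Now identify $X$ with $T\cap\Gamma_s$. Take $N$ linear equations of $\Gamma_s$ together with $n+1$ linear forms having no common zero on $X$. They define a finite surjective morphism $f\colon T\to\PP^{n+N}$ with $X=f^{-1}(\Pi)$, where $\Pi$ is a linear subspace of dimension $n$. Since $T$ is smooth along $X$, the sheaf $f_*\cO_T$ is locally free near $\Pi$.

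Let $\widetilde X\to X$ be a finite \'etale covering. It extends uniquely to the formal completion of $T$ along $X$. Pushing forward by $f$, we obtain a locally free algebra on the completion of $\PP^{n+N}$ along $\Pi$, with a homomorphism from the completion of $f_*\cO_T$. By (L2), the algebra and the homomorphism come from a neighbourhood $W$ of $\Pi$. So $\widetilde X\to X$ extends to a finite morphism onto $f^{-1}(W)$ which is \'etale over $X$. After shrinking $W$, it is \'etale everywhere and $f^{-1}(W)\subset T^\circ$.

The complement of $W$ does not meet $\Pi$, so its codimension is at least $n+1$. By (L3) the covering extends to $T^\circ$. It is therefore trivial.
\end{proof}

\subsection{Infinitesimal coverings}

We shall show that $X$ has no global $1$-forms when $q\geq5$. The geometric input is that $X$ contains many lines.

A line in $G$ through the point $S$ consists of the subspaces lying between a hyperplane $K\subset S$ and a space $S+kv$. We call $[v]\in\PP(V/S)$ its \emph{direction}.

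\begin{lemma}\label{lem:lines}
Assume $q\geq5$. Through every point of $X$ there pass two lines contained in $X$ with different directions.
\end{lemma}
\begin{proof}
Let $S\in X$. Choose a basis $e_1,\ldots,e_r$ of $S$ and a complement $C$ of $S$ in $V$, and put $\varphi=s(e_1\wedge\cdots\wedge e_r)$. Lines in $G$ through $S$ are parametrized by pairs
\[
([w],[v])\in\PP(\Lambda^{r-1}S)\times\PP(C)=\PP^{r-1}\times\PP^{q-1}.
\]
In Pl\"ucker coordinates, the corresponding line is spanned by $e_1\wedge\cdots\wedge e_r$ and $w\wedge v$. It lies in $X$ as soon as both $\varphi$ and $s(w\wedge v)$ vanish on $(S+kv)'$. Since $\varphi$ vanishes on $S'$, these conditions read
\[
\varphi(v')=0,\qquad s(w\wedge v)(e_j')=0\quad(1\leq j\leq r),\qquad s(w\wedge v)(v')=0.
\]
The first is the $q$-th power of a linear equation in $v$. The other $r+1$ equations have bidegrees $(1,1)$ and $(1,q+1)$, so they are sections of ample line bundles.

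Impose one further, arbitrary, linear equation on $v$. The two linear equations cut out a product of projective spaces of dimension at least
\[
(r-1)+(q-3)\geq r+1.
\]
On this product the remaining equations have a common zero. Thus every hyperplane in $\PP(C)$ contains the direction of a line in $X$ through $S$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:oneforms}
If $q\geq5$, then $H^0(X,\Omega^1_X)=0$.
\end{prop}
\begin{proof}
We have exact sequences
\[
0\to\cE^*|_X\to\Omega^1_G|_X\to\Omega^1_X\to0,\qquad
0\to\cE^*\to V'\otimes H^{-1}\to F^*\cQ\otimes H^{-1}\to0.
\]
It therefore suffices to prove the following three statements.

\emph{a) $H^0(X,\Omega^1_G|_X)=0$.} A section is a map $\cQ|_X\to\cS|_X$. Composing with the tautological maps gives an endomorphism of $V\otimes\cO_X$, that is, a constant matrix $A$. It satisfies $\operatorname{im}A\subset S\subset\ker A$ for all $S\in X$. If $A\neq0$, then all $S\in X$ contain a fixed line and lie in a fixed hyperplane. Such subspaces form a variety of dimension $(r-1)(q-1)<n$, a contradiction.

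\emph{b) $H^1(X,H^{-1}|_X)=0$.} By the Koszul resolution it suffices to check that
\[
H^{i+1}(G,\Lambda^iF^*\cS\otimes H^{-i-1})=0\qquad\text{for }0\leq i\leq r.
\]
Let $i<r$. By \eqref{eq:koszul}, the bundle $\Lambda^iF^*\cS$ has a resolution by direct sums of the bundles $\Sym^jF^*\cQ$ with $j\leq i$. These are associated with polynomial representations of degree $jq<(i+1)q$. So Lemma \ref{lem:Q} ii) applies with $t=i+1$. For $i=r$ the group is $H^{r+1}(G,\omega_G\otimes H^{-1})$. It vanishes by Serre duality and Kempf's theorem, because $r+1<rq$.

\emph{c) $H^0(X,(F^*\cQ\otimes H^{-1})|_X)=0$.} On a line through $S$ with direction $[v]$, the bundle $\cQ$ is $\cO(1)\oplus\cO^{\oplus(q-1)}$. The fibre at $S$ of the summand $\cO(1)$ is spanned by $v$. Hence $F^*\cQ\otimes H^{-1}$ restricts to
\[
\cO(q-1)\oplus\cO(-1)^{\oplus(q-1)},
\]
and the value at $S$ of any section over the line is proportional to $v'$. By Lemma \ref{lem:lines}, a section over $X$ vanishes at every point.
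\end{proof}

\begin{prop}\label{prop:nori}
If $q\geq5$, every torsor over $X$ under a finite $k$-group scheme is trivial.
\end{prop}
\begin{proof}
Let $\cV$ be a vector bundle whose pullback by the absolute Frobenius is trivial. The canonical connection on the pullback has the form $d+A$, where $A$ is a matrix of global $1$-forms. By Proposition \ref{prop:oneforms} we have $A=0$, so $\cV$ is trivial by Cartier descent \cite[Theorem 5.1]{katz}. By induction, every bundle trivialized by a power of Frobenius is trivial.

By Proposition \ref{prop:pi1}, a torsor under a finite group scheme reduces to the identity component. It is then trivialized by a power of Frobenius, so all its associated vector bundles are trivial. These bundles form the category of representations of Nori's fundamental group scheme \cite{nori}, which is therefore trivial.
\end{proof}

\section{Comparison with characteristic zero}\label{sec:comparison}

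It remains to exclude symplectic forms. After that we state the main result and discuss liftings.

\subsection{Symplectic forms}

\begin{prop}\label{prop:symplectic}
The class $\ch_3(T_X)\in H^6(X,\QQ_\ell(3))$ is non-zero. Consequently $T_X\not\simeq\Omega^1_X$, and $X$ is not symplectic.
\end{prop}
\begin{proof}
Let $y_1,\ldots,y_r$ be the Chern roots of $\cS^*$, and put $P_j=\sum_ay_a^j$, so that $P_1=c_1(H)$. The class of $T_X$ is the restriction of $N[\cS^*]-[\cS^*\otimes\cS]-[\cE]$, and the middle term is self-dual. The Chern roots of $\cE$ are $qy_a+P_1$. Hence $6\ch_3(T_X)$ is the restriction of
\[
\gamma=NP_3-\sum_a(qy_a+P_1)^3=(r+q-q^3)P_3-3q^2P_1P_2-(3q+r)P_1^3.
\]

Let $\PP^q\subset G$ parametrize the subspaces containing a fixed space of dimension $r-1$. On it $\cS^*\simeq\cO(1)\oplus\cO^{\oplus(r-1)}$, so $\gamma$ restricts to $-q(q+1)(q+2)P_1^3$. As $q\geq3$, this shows that $\gamma\neq0$. If $n\geq6$, we conclude by Lemma \ref{lem:lefschetz}.

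The only remaining case is $r=2$, $q=3$. Here $P_1^3-3P_1P_2+2P_3=0$, and so
\[
\gamma=-22P_3-27P_1P_2-11P_1^3=-10(P_1^3+3P_1P_2+2P_3)=-60\,c_3(\cQ).
\]
The class $c_3(\cQ)$ is that of the above $\PP^3$, on which $\cE\simeq\cO(4)\oplus\cO(1)$. Therefore
\[
\int_X\gamma\,P_1=-60\int_{\PP^3}c_2(\cE)\,P_1=-240\neq0.
\]

Finally, an isomorphism $T_X\simeq\Omega^1_X$ would give $\ch_3(T_X)=-\ch_3(T_X)$.
\end{proof}

\subsection{Failure of the decomposition}

\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $q\geq3$ be a power of $p$, and let $r\geq2$. There is a smooth projective variety $X$ over $k$, of dimension $r(q-1)$, with the following properties.
\begin{enumerate}[i)]
\item We have $\omega_X\simeq\cO_X$ and $H^*(X,\cO_X)\simeq k[x]/(x^{r+1})$, where $\deg x=q-1$.
\item The variety $X$ is simply connected. If $q\geq5$, its fundamental group scheme is trivial.
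\item It is not a product of two varieties of positive dimension.
\item It is neither Calabi--Yau nor symplectic in the sense of Definition \ref{def:blocks}.
\end{enumerate}
In particular, Questions 1 and 2 have negative answers over $k$.
\end{thm}
\begin{proof}
Part i) is Lemma \ref{lem:smooth} together with Theorem \ref{thm:ring}. Part ii) follows from Propositions \ref{prop:pi1} and \ref{prop:nori}. A product of two projective varieties of positive dimension has $b_2\geq2$, so iii) follows from Lemma \ref{lem:lefschetz}.

For iv), we have $0<q-1<n$. Both $H^{q-1}(X,\cO_X)$ and $H^0(X,\Omega_X^{q-1})$ are non-zero, by i) and Proposition \ref{prop:form}. So $X$ is not Calabi--Yau in either sense. It is not symplectic by Proposition \ref{prop:symplectic}.

Any $q\geq5$ now answers Question 1. For Question 2, an algebra with one generator is not a non-trivial tensor product of connected graded algebras. Moreover, our generator has degree at least four and non-zero square.
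\end{proof}

\subsection{Non-liftability}

\begin{thm}\label{thm:lift}
Let $X$ be the variety of Theorem \ref{thm:main}. Let $R$ be a discrete valuation ring of characteristic zero whose residue field $\kappa$ contains $k$. Then no smooth proper $R$-scheme has special fibre $X\otimes_k\kappa$.
\end{thm}
\begin{proof}
Suppose that $\mathcal X$ is such a scheme. Represent $R\Gamma(\mathcal X,\cO_{\mathcal X})$ by a minimal complex of free $R$-modules. By Theorem \ref{thm:ring}, its non-zero terms have rank one and lie in the degrees $i(q-1)$. No two of these degrees are adjacent, so the differentials vanish. Hence the generic fibre has $h^{q-1}(\cO)=1$.

Descend the generic fibre to a finitely generated field and embed that field in $\mathbb C$. We obtain a smooth proper complex variety $Y$ with $h^{0,q-1}(Y)=1$. By smooth proper base change, the rings $H^*(Y,\QQ_\ell)$ and $H^*(X,\QQ_\ell)$ are isomorphic. By Lemma \ref{lem:lefschetz}, in degrees below $n$ they agree with the cohomology of $G$, which is generated by the Chern classes of $\cS$.

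It follows that the odd cohomology of $Y$ vanishes in degrees below $n$. For $0<2j<n$, the quotient of $H^{2j}(Y,\QQ)$ by the products of classes of lower degree is a pure Hodge structure of dimension at most one. It is therefore of type $(j,j)$. By induction on $j$, all of $H^{2j}(Y,\QQ)$ is of type $(j,j)$. Since $0<q-1<n$, this gives $h^{0,q-1}(Y)=0$, a contradiction.
\end{proof}

\begin{thebibliography}{ABW82}

\bibitem[ABW82]{abw} K.~Akin, D.~Buchsbaum and J.~Weyman, Schur functors and Schur complexes, \emph{Adv. Math.} 44 (1982).

\bibitem[Bea83]{beauville} A.~Beauville, Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle, \emph{J. Differential Geom.} 18 (1983).

\bibitem[BLV15]{blv} R.-O.~Buchweitz, G.~Leuschke and M.~Van den Bergh, On the derived category of Grassmannians in arbitrary characteristic, \emph{Compos. Math.} 151 (2015).

\bibitem[BM76]{bm} E.~Bombieri and D.~Mumford, Enriques' classification of surfaces in char.~$p$, III, \emph{Invent. Math.} 35 (1976).

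\bibitem[Bog74]{bogomolov} F.~Bogomolov, On the decomposition of K\"ahler manifolds with trivial canonical class, \emph{Mat. Sb.} 93 (1974).

\bibitem[BT24]{bt} L.~Brantner and L.~Taelman, Deformations and lifts of Calabi--Yau varieties in characteristic $p$, preprint, 2024.

\bibitem[Har70]{hartshorne} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[Hir99]{hirokado} M.~Hirokado, A non-liftable Calabi--Yau threefold in characteristic 3, \emph{Tohoku Math. J.} 51 (1999).

\bibitem[Jan03]{jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Jou83]{jouanolou} J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem[Kat70]{katz} N.~Katz, Nilpotent connections and the monodromy theorem, \emph{Publ. Math. IH\'ES} 39 (1970).

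\bibitem[Kol95]{kollar} J.~Koll\'ar, Nonrational hypersurfaces, \emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem[Kru18]{krug} A.~Krug, Varieties with $\PP$-units, \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem[LR97]{lr} N.~Lauritzen and A.~P.~Rao, Elementary counterexamples to Kodaira vanishing in prime characteristic, \emph{Proc. Indian Acad. Sci. Math. Sci.} 107 (1997).

\bibitem[Nor82]{nori} M.~Nori, The fundamental group-scheme, \emph{Proc. Indian Acad. Sci. Math. Sci.} 91 (1982).

\bibitem[PZ19]{pz} Zs.~Patakfalvi and M.~Zdanowicz, On the Beauville--Bogomolov decomposition in characteristic $p\geq0$, arXiv:1912.12742.

\bibitem[Rei19]{reid} M.~Reid, The Tate--Oort group scheme $\mathbb{TO}_p$, \emph{Proc. Steklov Inst. Math.} 307 (2019).

\bibitem[Sch04]{schroer} S.~Schr\"oer, Some Calabi--Yau threefolds with obstructed deformations over the Witt vectors, \emph{Compos. Math.} 140 (2004).

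\bibitem[SGA1]{sga1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Som78]{sommese} A.~Sommese, Submanifolds of abelian varieties, \emph{Math. Ann.} 233 (1978).

\bibitem[Sri21]{srivastava} T.~K.~Srivastava, Pathologies of the Hilbert scheme of points of a supersingular Enriques surface, \emph{Bull. Sci. Math.} 167 (2021).

\bibitem[Tot19]{totaro} B.~Totaro, The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay, \emph{J. Algebraic Geom.} 28 (2019).

\end{thebibliography}

\end{document}
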